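\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmnn}{Theorem}

\begin{document}

\title{A Sharp Lower Bound for the Number of Short Periods of a Riemann Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

The problem of saying what distinguishes the period matrix of a compact Riemann surface from an arbitrary point of the Siegel upper half-space goes back to Riemann. For special surfaces, much information comes from explicit formulae for theta constants. Thomae \cite{Th} found these for hyperelliptic curves, and Kopeliovich and Zemel \cite{KZ} obtained them for general abelian covers of $\mathbb{CP}^{1}$, listing the relations satisfied by period matrices among their motivations.

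For arbitrary surfaces, Buser and Sarnak \cite{BS} found a constraint of a metric kind. A principally polarized abelian variety of dimension $g$ has a period lattice $\Lambda$ of covolume 1 in a Euclidean space of dimension $2g$. Let $m(\Lambda)$ be the least squared length of a non-zero period. They showed that $m(\Lambda)$ can have order $g$, while every Jacobian satisfies
\[m(\Lambda)\leq\tfrac{3}{\pi}\log(4g+3).\]
Their proof uses short hyperbolic geodesics. Lazarsfeld \cite{La} gave an algebro-geometric approach, which leads to a bound of order $\sqrt{g}$. Further successive minima were estimated in \cite{Mu} and, for hyperelliptic curves, in \cite{BMM}. The result closest to ours is that of Balacheff, Parlier, and Sabourau \cite{BPS}, who produced $\delta g$ independent periods of squared length $O_{\delta}(\log g)$ for any $\delta<1$. For the number of periods of squared length up to a small multiple of $g$, this gives only a subexponential lower bound.

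We show that every Jacobian has exponentially many such periods, and we find the best possible exponent for the number of periods in a ball. Write $\nu(x)=\pi|x|^{2}$, let $N(L)$ be the number of $\lambda\in\Lambda$ with $\nu(\lambda)\leq L$, and let $M(L)$ be the largest number of periods in a translate of the ball $\{\nu\leq L\}$. The following statement combines Theorems \ref{main} and \ref{sharp}.

\begin{thmnn}
There are absolute constants $c,C>0$ with the following properties. Every compact Riemann surface $X$ of genus $g\geq2$ satisfies
\[M(L)\geq c\,\frac{e^{L}}{gL}\qquad\text{for all }1\leq L\leq\frac{g}{2}.\]
In every sufficiently large genus there is a surface with $M(L)\leq e^{L+Cg/\sqrt{\log g}}$ for all $L$. In particular
\[\lim_{g\to\infty}\frac{1}{g}\min_{X}\log M(\alpha g)=\alpha\qquad\text{for }0<\alpha\leq\tfrac{1}{2}.\]
\end{thmnn}

For comparison, in every dimension there is a principally polarized abelian variety with $M(g/6)\leq10$. The theorem and its proof have three further consequences.
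\begin{enumerate}[(a)]
\item Every Jacobian satisfies $N(2L+1)\geq ce^{L}/(gL^{2})$ in the same range, as well as $m(\Lambda)\leq\big(\frac{2}{\pi}+o(1)\big)\log g$. The latter lowers the Buser--Sarnak constant.
\item The ball may be centered at the origin, with the same exponent, whenever $\log g$ and a suitable diameter of $X$ are $o(L)$.
\item The extremal case is rigid. If $M(g/2)=e^{g/2+o(g)}$, then the growth rate of $M(\alpha g)$ is determined for every $\alpha>0$, and $4^{g-o(g)}$ theta constants with half-integer characteristics are non-zero.
\end{enumerate}
We do not know whether the lower bound holds for all surfaces when $\frac{g}{2}<L<g$, nor whether the diameter condition in (b) can be removed.

\smallskip

Like the proofs of Thomae formulae in \cite{KZ}, our argument expands a kernel built from the prime form along the diagonal. We use the inverse square of Klein's prime form. It is a meromorphic differential on the homology cover of $X$, with one pole for each period and with Gaussian decay. After multiplying it by a linear function and averaging over the base point, the residue at $\lambda$ becomes
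\[e^{-\nu(\lambda)}\big(g-2\nu(\lambda)\big),\]
which is positive for $\nu(\lambda)<\frac{g}{2}$. On the sphere $\nu=L$ the differential has size about $e^{-L}$. The residue theorem therefore forces about $e^{L}$ sheets of the cover to cross that sphere.

This identity was suggested by the $SU(2)$ symmetry of the compact boson at the self-dual radius (see \cite{DVV}), although no physical reasoning enters the proofs. The upper bound combines the bosonization formula, with the constants recorded in \cite{We}, and a truncation of heat traces similar to that of \cite{Na}. One step in the proof of rigidity adapts an argument of Hartman, Keller, and Stoica \cite{HKS}.

\smallskip

There are 7 sections. Section \ref{Lattice} collects facts on period lattices and their theta series. Section \ref{Diff} constructs the differential and computes its residues, and Section \ref{Prime} bounds the prime form uniformly over the moduli space. The lower bound is proved in Section \ref{Lower}. Section \ref{Upper} shows that its exponent is optimal, Section \ref{Rigid} treats the extremal case, and Section \ref{Examples} gives examples.

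\section*{List of Notation}

$a(P)$ --- The norm of the derivative of the Abel--Jacobi map at $P$, in the metric $\rho$.

\noindent $c$, $C$ --- Positive absolute constants, which may change from line to line.

\noindent $E$, $\|E\|$ --- The prime form and its single-valued norm.

\noindent $\eta$ --- The differential from Equation \eqref{etadef}.

\noindent $H$ --- The Hermitian form of the principal polarization.

\noindent $k(P,Q)$ --- The value of $\|E(P,Q)\|^{-2}$ in the metric $\rho$.

\noindent $\Lambda$ --- The period lattice.

\noindent $M(L)$, $M^{*}(L)$, $N(L)$ --- The counting functions from Equation \eqref{counts}.

\noindent $\nu(x)$ --- The number $\pi H(x,x)$.

\noindent $\rho$ --- The metric of Section \ref{Prime}, with distance $d$ and area element $dA$.

\noindent $T$ --- The normalized squared norm of the Riemann theta function.

\noindent $\vartheta$ --- The theta series of $\Lambda$.

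\noindent $u$ --- The Abel--Jacobi map on divisors of degree 0.

\noindent $\widetilde{X}$ --- The homology cover of $X$.

\section{Period Lattices and Their Theta Series \label{Lattice}}

This section fixes the normalizations and records some consequences of Poisson summation. Its two lemmas hold for every principally polarized abelian variety.

\smallskip

Let $X$ be a compact Riemann surface of genus $g\geq2$ with a canonical homology basis. Let $v=(v_{1},\ldots,v_{g})^{t}$ be the vector of normalized holomorphic differentials and $\tau$ the period matrix. Set
\[Y=\operatorname{Im}\tau,\qquad\Lambda=\mathbb{Z}^{g}+\tau\mathbb{Z}^{g},\qquad H(x,y)=x^{t}Y^{-1}\overline{y},\]
as well as $|x|^{2}=H(x,x)$ and $\nu(x)=\pi|x|^{2}$. For $y\in\mathbb{C}^{g}/\Lambda$ let $N(L,y)$ be the number of points $x\in y+\Lambda$ with $\nu(x)\leq L$, and define
\begin{equation}
\begin{gathered}
N(L)=N(L,0),\qquad M(L)=\max_{y}N(L,y),\\
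M^{*}(L)=\max_{P,Q\in X}N\big(L,u(P-Q)\big).
\end{gathered} \label{counts}
\end{equation}
Thus $N(L)\leq M^{*}(L)\leq M(L)$.

The lattice $\Lambda$ has covolume 1 for $\operatorname{Re}H$, and its dual lattice $i\Lambda$ is isometric to it. Its theta series therefore satisfies
\begin{equation}
\vartheta(s)=\sum_{\lambda\in\Lambda}e^{-s\nu(\lambda)}=s^{-g}\vartheta(1/s),\qquad s>0. \label{funceq}
\end{equation}
Put $\phi(\alpha)=\alpha$ for $0<\alpha\leq1$ and $\phi(\alpha)=1+\log\alpha$ for $\alpha\geq1$.

\begin{lem}
For every $\alpha>0$ we have $M(\alpha g)\leq\vartheta(1)e^{g\phi(\alpha)}\leq\vartheta(1)e^{\alpha g}$. \label{countup}
\end{lem}

\begin{proof}
The function $y\mapsto\sum_{\lambda}e^{-s\nu(\lambda+y)}$ has positive Fourier coefficients, so it is largest at $y=0$. Hence $M(L)\leq e^{sL}\vartheta(s)$. Take $s=1$ if $\alpha\leq1$. Otherwise take $s=1/\alpha$, and use $\vartheta(1/\alpha)=\alpha^{g}\vartheta(\alpha)\leq\alpha^{g}\vartheta(1)$.
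\end{proof}

The number $\vartheta(1)$ can be read off from the Riemann theta function. Consider the $\Lambda$-periodic function
\[T(\zeta)=2^{g/2}(\det Y)^{1/2}\exp\big(-2\pi\operatorname{Im}\zeta^{t}\,Y^{-1}\operatorname{Im}\zeta\big)\,|\theta(\zeta,\tau)|^{2}.\]

\begin{lem}
We have $\vartheta(1)\leq\max T$. If $e$ runs over the $4^{g}$ half-integer characteristics then
\[\vartheta(1)^{2}=2^{-g}\det Y\sum_{e}|\theta[e](0,\tau)|^{4},\]
and at least $4^{g}/\vartheta(1)^{2}$ of the numbers $\theta[e](0,\tau)$ are non-zero. \label{thetaconst}
\end{lem}

\begin{proof}
Multiplying the theta series by its conjugate and unfolding one summation turns each Fourier coefficient of $T$ into a Gaussian integral. This gives the classical expansion
\[T(\zeta)=\sum_{\lambda=m+\tau n\in\Lambda}(-1)^{m^{t}n}e^{-\nu(\lambda)/2}e^{2\pi i\operatorname{Im}H(\zeta,\lambda)}.\]
The means of $T$ and $T^{2}$ over the torus are thus $1$ and $\vartheta(1)$, which yields the first claim.

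Averaging over the half-periods retains only the frequencies in $2\Lambda$. The average of $T$ is therefore $\vartheta(2)\geq1$. In the average of $T^{2}$ the surviving pairs of periods are $(\lambda+\mu,\lambda-\mu)$ with $\lambda,\mu\in\Lambda$. The two signs in such a pair agree, so this average is $\vartheta(1)^{2}$. Since $T(e)=2^{g/2}(\det Y)^{1/2}|\theta[e](0,\tau)|^{2}$, the formula follows, and the Cauchy--Schwarz inequality gives the last claim.
\end{proof}

\section{A Differential with Gaussian Decay \label{Diff}}

Here we derive the identity on which the lower bound rests. It uses the curve $X$, and not only its Jacobian.

\smallskip

Let $\widetilde{X}\to X$ be the cover with deck group $H_{1}(X,\mathbb{Z})=\Lambda$. Fix $Q\in X$, a lift $\widetilde{Q}$, and a coordinate $z$ centered at $Q$. Set
\[x(\widetilde{P})=\int_{\widetilde{Q}}^{\widetilde{P}}v\in\mathbb{C}^{g},\qquad w=\frac{v}{dz}(Q)\in\mathbb{C}^{g}.\]
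The map $x$ is holomorphic and satisfies $x(\lambda\widetilde{P})=x(\widetilde{P})+\lambda$. It is therefore proper, and it takes the fiber over $P$ bijectively onto the coset $u(P-Q)$.

We recall from Chapter II of \cite{Fa1} the properties of the prime form $E$. Its square is a symmetric holomorphic $(-1,-1)$-form on $\widetilde{X}\times\widetilde{X}$. It vanishes only at pairs of points with the same image in $X$. In the coordinate $z$ it equals $z^{2}\big(1+O(z^{2})\big)$ when $\widetilde{P}$ is near $\widetilde{Q}$. Moving $\widetilde{P}$ by $\lambda=m+\tau n$ multiplies it by $\exp(-2\pi in^{t}\tau n-4\pi in^{t}x)$. Trivializing the second variable by $dz$, we define
\begin{equation}
\eta=\frac{\exp(-\pi x^{t}Y^{-1}x)}{E(\widetilde{P},\widetilde{Q})^{2}},\qquad\|E\|=|E|\exp\big(-\pi\operatorname{Im}x^{t}\,Y^{-1}\operatorname{Im}x\big). \label{etadef}
\end{equation}

\begin{prop}
The norm $\|E\|$ descends to $X\times X$, and $\eta$ is a meromorphic differential on $\widetilde{X}$ with
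\[|\eta|=e^{-\nu(x)}\|E(P,Q)\|^{-2}.\]
Its poles are the points $\lambda\widetilde{Q}$ with $\lambda\in\Lambda$, and
\[\operatorname{Res}_{\lambda\widetilde{Q}}H(x,w)\eta=e^{-\nu(\lambda)}\big(|w|^{2}-2\pi|H(\lambda,w)|^{2}\big).\] \label{residue}
\end{prop}

\begin{proof}
The formula for $|\eta|$ follows from the definitions. For $\lambda=m+\tau n$ we have $\lambda-\overline{\lambda}=2iYn$, so that
\[x^{t}Y^{-1}\lambda=H(x,\lambda)+2in^{t}x,\qquad\lambda^{t}Y^{-1}\lambda=|\lambda|^{2}+2i(m^{t}n+n^{t}\tau n).\]
Combining these with the transformation law of $E^{2}$ gives
\begin{equation}
\lambda^{*}\eta=\exp\big(-2\pi H(x,\lambda)-\nu(\lambda)\big)\eta. \label{etatrans}
\end{equation}
Hence $e^{\nu(x)}|\eta|$ is $\Lambda$-invariant, and $\|E\|$ descends.

Near $\widetilde{Q}$ we have $x=zw+O(z^{2})$ and $\eta=\big(z^{-2}+O(1)\big)dz$. By Equation \eqref{etatrans}, the expansion of $H(x,w)\eta$ at $\lambda\widetilde{Q}$ is
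\[e^{-\nu(\lambda)}\Big[\big(H(\lambda,w)+z|w|^{2}\big)\big(1-2\pi zH(w,\lambda)\big)z^{-2}+O(1)\Big]dz,\]
and the coefficient of $z^{-1}$ is the stated one.
\end{proof}

Applying Stokes' Theorem outside small discs around the poles gives the following.

\begin{cor}
Let $\Psi$ be a smooth compactly supported function on $\widetilde{X}$ that is constant near each point $\lambda\widetilde{Q}$. Then
\[\sum_{\lambda\in\Lambda}\Psi(\lambda\widetilde{Q})e^{-\nu(\lambda)}\big(|w|^{2}-2\pi|H(\lambda,w)|^{2}\big)=-\frac{1}{2\pi i}\int_{\widetilde{X}}d\Psi\wedge H(x,w)\eta.\] \label{Stokes}
\end{cor}

The residues simplify when $Q$ varies over $X$. Riemann's bilinear relations read $\frac{i}{2}\int_{X}v_{r}\wedge\overline{v_{s}}=Y_{rs}$, and therefore
\begin{equation}
\int_{X}|w|^{2}\,\tfrac{i}{2}dz\wedge d\overline{z}=g,\qquad\int_{X}|H(\lambda,w)|^{2}\,\tfrac{i}{2}dz\wedge d\overline{z}=|\lambda|^{2}. \label{bilinear}
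\end{equation}
The integral of the residue at $\lambda\widetilde{Q}$ is thus $e^{-\nu(\lambda)}\big(g-2\nu(\lambda)\big)$.

\section{Uniform Estimates for the Prime Form \label{Prime}}

To use Corollary \ref{Stokes} we need a bound for $\|E\|^{-2}$ that remains valid as $X$ degenerates. We obtain it in a metric in which the thin parts of $X$ are long flat cylinders.

\smallskip

Give $X$ its hyperbolic metric. By the Collar Theorem (Section 4.1 of \cite{Bu}), there are at most $3g-3$ primitive closed geodesics of length $\ell<1$, and they have disjoint collars. In such a collar, the curves at distance $r$ from the geodesic have length $\ell\cosh r$, which exceeds 2 at the boundary. On the part where $\ell\cosh r\leq1$ we divide the line element by $\ell\cosh r$, and elsewhere we leave it unchanged.

This defines a continuous conformal metric $\rho$. The modified parts are flat cylinders of circumference 1, and their complement $X_{0}$ has area at most $4\pi(g-1)$. We write $d$, $dA$, and $\operatorname{diam}_{\rho}X$ for the distance, the area element, and the diameter.

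In the flat coordinate of a collar, the density of $\rho$ is $\max\{1,\ell\cosh r\}$. Its logarithm is 2-Lipschitz where $\ell\cosh r\leq2$. On $X_{0}$ the hyperbolic injectivity radius is bounded below. Hence there is an absolute constant $0<r_{0}\leq\frac{1}{4}$ such that every $P\in X$ is the center of a holomorphic chart $z_{P}:U_{P}\to\{|z|<r_{0}\}$ with
\begin{equation}
\tfrac{1}{2}|dz_{P}|\leq\rho\leq2|dz_{P}|\ \text{ on }U_{P},\qquad\rho=|dz_{P}|\ \text{ at }P. \label{charts}
\end{equation}
It follows that balls of bounded radius have bounded area. Let $k(P,Q)$ be the value of $\|E(P,Q)\|^{-2}$ in the coordinates $z_{P}$ and $z_{Q}$. This function is symmetric. We also put
\[a(P)=\Big|\frac{v}{dz_{P}}(P)\Big|,\qquad b(P)=\sup_{|z_{P}|\leq r_{0}/2}\Big|\frac{v}{dz_{P}}\Big|.\]

\begin{lem}
We have $\int_{X}a^{2}dA=g$, $\int_{X}b^{2}dA\leq Cg$, and $b\leq C$. Moreover, the coset $u(P-Q)$ contains a vector $y$ with $\nu(y)\leq C\big(1+d(P,Q)\big)$. \label{AJ}
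\end{lem}

\begin{proof}
The first equality is Equation \eqref{bilinear}. The sub-mean value inequality gives $b(P)^{2}\leq C\int_{U_{P}}a^{2}dA$, and integrating over $P$ gives the second claim. Next, $|v/dz|$ is the supremum of $|\omega/dz|$ over holomorphic differentials $\omega$ with $\frac{i}{2}\int_{X}\omega\wedge\overline{\omega}=1$. The same inequality, applied to $\omega$, gives $b\leq C$.

Finally, choose points $P_{j}$ at spacing $r_{0}/4$ along a shortest path from $Q$ to $P$. For $\omega$ as above, the squared modulus of its integral along the $j$th segment is at most $C\int_{U_{P_{j}}}\frac{i}{2}\omega\wedge\overline{\omega}$. The sets $U_{P_{j}}$ have bounded overlap because the path is shortest. Hence $\big|\int_{Q}^{P}\omega\big|^{2}\leq C\big(1+d(P,Q)\big)$ by Cauchy--Schwarz. Taking the supremum over $\omega$ bounds $\big|\int_{Q}^{P}v\big|^{2}$.
\end{proof}

The next lemma is an instance of Gr\"{o}tzsch's length-area argument.

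\begin{lem}
Suppose that $r<r_{0}$ and that the discs $\{|z_{P}|\leq r\}$ and $\{|z_{Q}|\leq r\}$ are disjoint. Then $k(P,Q)\leq r^{-2}$.

Suppose in addition that $X$ contains two flat cylinders of circumference 1 and length $t$, disjoint from each other and from the discs, whose core curves together bound a region containing $P$ but not $Q$. Then $k(P,Q)\leq r^{-2}e^{-\pi t}$. \label{Grotzsch}
\end{lem}

\begin{proof}
Write $k=k(P,Q)$, and consider
\[h(R)=\log\|E(R,Q)\|-\log\|E(R,P)\|,\]
with the coordinates at $P$ and $Q$ fixed. This is a function on $X\setminus\{P,Q\}$. It is harmonic, since the quadratic terms from Equation \eqref{etadef} differ by an affine function of $\operatorname{Im}\int^{R}v$. Near $P$ and $Q$ respectively we have
\[h=-\log|z_{P}|-\tfrac{1}{2}\log k+O(|z_{P}|),\qquad h=\log|z_{Q}|+\tfrac{1}{2}\log k+O(|z_{Q}|).\]
By Green's formula, the Dirichlet integral of $h$ outside the two discs of radius $\varepsilon$ equals $2\pi(-2\log\varepsilon-\log k)+o(1)$ as $\varepsilon\to0$.

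The flux of $h$ through any cycle separating $P$ from $Q$ has absolute value $2\pi$. By Cauchy--Schwarz, each of the two annuli $\varepsilon\leq|z|\leq r$ contributes at least $2\pi\log(r/\varepsilon)$ to the Dirichlet integral. This gives $-\log k\geq2\log r$. If the cylinders are present, the fluxes through them satisfy $f_{1}+f_{2}=2\pi$. They then contribute at least $t(f_{1}^{2}+f_{2}^{2})\geq2\pi^{2}t$ more, and so $-\log k\geq2\log r+\pi t$.
\end{proof}

\begin{prop}
We have $k(P,Q)\leq C\min\{1,d(P,Q)\}^{-2}$. For every $Q\in X$ and $0<\varepsilon<1$,
\[\int_{d(P,Q)\geq\varepsilon}k(P,Q)\,dA(P)\leq C\big(g+\log\tfrac{1}{\varepsilon}\big).\] \label{Schur}
\end{prop}

\begin{proof}
The first claim is Lemma \ref{Grotzsch} with $r=\min\{r_{0}/2,d(P,Q)/5\}$. Put
\[p=\min\{d(P,X_{0}),d(P,Q)\}.\]
The points $P$ with $p\leq3$ form a set of area at most $Cg$. By the first claim, their contribution to the integral is at most $C\big(g+\log\frac{1}{\varepsilon}\big)$.

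If $p>3$ then $P$ lies in one of the flat cylinders. Let $s$ be the axial coordinate there, with $s(P)=0$. The region $|s|\leq p-2$ lies within distance $p-\frac{3}{2}$ of $P$, so it does not meet $U_{Q}$. Lemma \ref{Grotzsch}, applied with $r=r_{0}/2$ and the cylinders $1\leq\pm s\leq p-2$, gives $k(P,Q)\leq Ce^{-\pi p}$.

The integral of $e^{-\pi d(P,X_{0})}$ over each of the at most $3g-3$ cylinders is bounded. If instead $p=d(P,Q)<d(P,X_{0})$, then $P$ and $Q$ lie in the same cylinder and $p$ is at least their axial distance. These points contribute at most $C$ in total.
\end{proof}

\section{The Lower Bound \label{Lower}}

We now apply Corollary \ref{Stokes} to a function that cuts off $\widetilde{X}$ near the sphere $\nu=L$, and then average over $Q$.

\smallskip

For $3\leq L\leq g$ fix a smooth function $\psi:\mathbb{R}\to[0,1]$ with $|\psi'|\leq2$, which equals 1 on $(-\infty,L-2]$ and 0 on $[L-1,\infty)$. Define
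\begin{equation}
S(L)=\sum_{\lambda\in\Lambda}\psi\big(\nu(\lambda)\big)e^{-\nu(\lambda)}\big(g-2\nu(\lambda)\big). \label{Sdef}
\end{equation}

\begin{prop}
For $3\leq L\leq g$ we have $|S(L)|\leq Cg^{2}Le^{-L}M^{*}(L)$. \label{flux}
\end{prop}

\begin{proof}
Fix $Q$ and take $z=z_{Q}$, so that $|w|=a(Q)$. We first modify $x$ to make it constant near the poles. On the sheet over $U_{Q}$ through $\lambda\widetilde{Q}$ we have $x=\lambda+x_{0}(z)$, where $|x_{0}(z)|\leq b(Q)|z|$ for $|z|\leq r_{0}/2$. Let $\chi:[0,\infty)\to[0,1]$ be a fixed smooth function that equals 1 on $[0,1]$ and 0 on $[2,\infty)$. Put $\varepsilon=c_{0}/\sqrt{g}$, with a small absolute constant $c_{0}\leq r_{0}/4$. Define
\[\widehat{x}=x-\chi(|z|/\varepsilon)\,x_{0}(z)\]
over $U_{Q}$, and $\widehat{x}=x$ elsewhere. Then $|\widehat{x}-x|\leq C\varepsilon$ by Lemma \ref{AJ}. Measured in $\rho$, the derivative of $\widehat{x}$ vanishes over $|z|\leq\varepsilon$, is at most $Cb(Q)$ over $\varepsilon\leq|z|\leq2\varepsilon$, and has norm $a(P)$ over every other point $P$. These other points satisfy $d(P,Q)\geq\varepsilon$.

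Apply Corollary \ref{Stokes} with $\Psi=\psi\big(\nu(\widehat{x})\big)$. Its left hand side is
\[\Sigma(Q)=\sum_{\lambda\in\Lambda}\psi\big(\nu(\lambda)\big)e^{-\nu(\lambda)}\big(|w|^{2}-2\pi|H(\lambda,w)|^{2}\big).\]
This is a finite sum, and $\int_{X}\Sigma\,dA=S(L)$ by Equation \eqref{bilinear}.

On the support of $d\Psi$ we have $L-2\leq\nu(\widehat{x})\leq L-1$. As $L\leq g$, a small enough $c_{0}$ ensures that $L-3\leq\nu(x)\leq L$ there. Hence this support contains at most $M^{*}(L)$ points of each fiber of $\widetilde{X}\to X$. At each of them,
\[|d\Psi|\leq C\sqrt{L}\,|d\widehat{x}|,\qquad|H(x,w)|\leq\sqrt{L}\,a(Q),\qquad|\eta|\leq e^{3-L}k(P,Q),\]
where the last bound comes from Proposition \ref{residue}. The integral of $k$ over the annulus $\varepsilon\leq|z|\leq2\varepsilon$ is bounded, by Proposition \ref{Schur}. Therefore
\[|\Sigma(Q)|\leq CLe^{-L}M^{*}(L)\,a(Q)\bigg[b(Q)+\int_{d(P,Q)\geq\varepsilon}k(P,Q)a(P)\,dA(P)\bigg].\]

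It remains to integrate over $Q$. Lemma \ref{AJ} gives $\int_{X}ab\,dA\leq Cg$. Using $2a(P)a(Q)\leq a(P)^{2}+a(Q)^{2}$, the symmetry of $k$, and Proposition \ref{Schur}, we also get
\[\iint_{d(P,Q)\geq\varepsilon}k(P,Q)a(P)a(Q)\,dA(P)\,dA(Q)\leq Cg\int_{X}a^{2}dA=Cg^{2}.\]
Together these give the stated bound.
\end{proof}

\begin{thm}
For every compact Riemann surface of genus $g\geq2$ and every $1\leq L\leq\frac{g}{2}$ we have
\[M(L)\geq M^{*}(L)\geq c\,\frac{e^{L}}{gL}.\] \label{main}
\end{thm}

\begin{proof}
For $L<3$ it suffices that $M^{*}(L)\geq1$. For $3\leq L\leq\frac{g}{2}$ all the terms in Equation \eqref{Sdef} are non-negative, and the term $\lambda=0$ equals $g$. Thus $S(L)\geq g$, and Proposition \ref{flux} applies.
\end{proof}

For balls centered at the origin we deduce the following.

\begin{cor}
Let $1\leq L\leq\frac{g}{2}$, and put $D=C(1+\operatorname{diam}_{\rho}X)$ with $C$ as in Lemma \ref{AJ}. Then
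\[N\big((\sqrt{L}+\sqrt{D})^{2}\big)\geq c\,\frac{e^{L}}{gL}\qquad\text{and}\qquad N(2L+1)\geq c\,\frac{e^{L}}{gL^{2}}.\]
In addition, $\pi m(\Lambda)\leq2\log g+4\log\log g+C$. \label{centered}
\end{cor}

\begin{proof}
By Lemma \ref{AJ} each coset $u(P-Q)$ has a representative $y$ with $\nu(y)\leq D$. The first bound then follows from Theorem \ref{main} and the triangle inequality.

Next let $x_{1},\ldots,x_{n}$, with $n=M(L)$, be distinct points of one coset of $\Lambda$ that satisfy $\nu(x_{i})\leq L$. Their differences are periods, and
\begin{equation}
\sum_{i,j}\nu(x_{i}-x_{j})=2n\sum_{i}\nu(x_{i})-2\nu\Big(\sum_{i}x_{i}\Big)\leq2n^{2}L. \label{pairs}
\end{equation}
So at least $n^{2}/(2L+1)$ ordered pairs have $\nu(x_{i}-x_{j})\leq2L+1$. Some $i$ is the first entry of at least $n/(2L+1)$ of them, which gives the second bound.

For $n\geq2$, Equation \eqref{pairs} also gives $\pi m(\Lambda)\leq2Ln/(n-1)$. Take $L=\log g+2\log\log g+C_{1}$. If $C_{1}$ is a large enough constant, then for large $g$ we have $L\leq\frac{g}{2}$ and $n\geq1+\log g$. Hence $\pi m(\Lambda)\leq2L+C$. The finitely many remaining genera are covered by Minkowski's Theorem.
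\end{proof}

In particular $N(L)\geq e^{(1-o(1))L}$ whenever $L\leq\frac{g}{2}$ and $\log g+\operatorname{diam}_{\rho}X=o(L)$.

\section{Sharpness of the Exponent \label{Upper}}

By Lemmas \ref{countup} and \ref{thetaconst}, a bound for $T$ gives a bound for $M(L)$. In this section we bound $T$ on surfaces with few short geodesics.

\smallskip

We now work with the hyperbolic metric, whose Laplacian we denote by $\Delta$. A line bundle $\xi$ of degree $g-1$ is a square root of the canonical bundle tensored with a flat unitary bundle, and so it inherits a metric. Let $\square_{\xi}$ be its Dolbeault Laplacian, normalized to have the same principal symbol as $\Delta$. Determinants are zeta-regularized, $\det'$ omits the zero eigenvalue, and $\zeta_{R}$ is the Riemann zeta function. We use the following form of the bosonization formula.

\begin{prop}
If $h^{0}(\xi)=0$ and $\zeta$ is the point of the Jacobian that corresponds to $\xi$ under Riemann's theorem, then
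\[\det\square_{\xi}\cdot\bigg(\frac{\det'\Delta}{4\pi(g-1)}\bigg)^{1/2}=e^{(g-1)\beta}\,2^{-g/2}\,T(\zeta),\]
where $\beta=6\zeta_{R}'(-1)-\frac{1}{4}+\frac{1}{2}\log4\pi$. \label{boson}
\end{prop}

For the Arakelov metric this is the case of degree $g-1$ in the formula of \cite{Fa2}, as stated in Equation (1.3) and Corollary 1.4 of \cite{We}. The constant there is $(2\pi)^{g+1}e^{c_{g}/4}$, with
\[c_{g}=-8\log2\pi+(g-1)\big(24\zeta_{R}'(-1)-1-2\log\pi\big),\]
and it equals $e^{(g-1)\beta}$. By Polyakov's formula (see Section 2 of \cite{We}), the conformal variation of $\log\det\square_{\xi}$ is $-\frac{1}{2}$ times that of $\log(\det'\Delta/\mathrm{area})$. The identity therefore holds for the hyperbolic metric too.

We also need the Selberg trace formula for functions and for spinors (\cite{He}, \cite{Sa}). For the heat kernels it reads
\[\operatorname{Tr}e^{-t\Delta}=(g-1)I_{0}(t)+e^{-t/4}W_{1}(t),\qquad\operatorname{Tr}e^{-t\square_{\xi}}=(g-1)I_{1}(t)+W_{\sigma}(t),\]
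where
\[I_{0}(t)=\int_{\mathbb{R}}e^{-t(r^{2}+1/4)}r\tanh\pi r\,dr,\qquad I_{1}(t)=\int_{\mathbb{R}}e^{-tr^{2}}r\coth\pi r\,dr,\]
and
\[W_{\sigma}(t)=\frac{1}{\sqrt{4\pi t}}\sum_{\gamma}\frac{\sigma(\gamma)\ell_{0}(\gamma)}{2\sinh(\ell(\gamma)/2)}e^{-\ell(\gamma)^{2}/4t}.\]
The sum runs over oriented closed geodesics, $\ell$ is the length, and $\ell_{0}$ is the length of the underlying primitive geodesic. The multipliers $\sigma(\gamma)$ depend on $\xi$ and have modulus 1. In $W_{1}$ they are replaced by 1.

The contributions of $I_{0}$ and $I_{1}$ to the determinants are
\[\kappa_{j}=-\frac{d}{ds}\bigg|_{s=0}\frac{1}{\Gamma(s)}\int_{0}^{U}I_{j}(t)t^{s-1}dt-\int_{U}^{\infty}I_{j}(t)\frac{dt}{t},\]
which do not depend on $U>0$. Their values are
\[\kappa_{0}=4\zeta_{R}'(-1)-\tfrac{1}{2}+\log2\pi,\qquad\kappa_{1}=4\zeta_{R}'(-1).\]
The first is the constant in the formula $\det'\Delta=e^{(g-1)\kappa_{0}}Z'(1)$ of \cite{Sa}, where $Z$ is the Selberg zeta function. For the second, write
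\[I_{1}(t)=\frac{1}{t}+4\int_{0}^{\infty}\frac{re^{-tr^{2}}}{e^{2\pi r}-1}dr.\]
The term $\frac{1}{t}$ contributes nothing. The Mellin transform of the other term, divided by $\Gamma(s)$, is $-2\zeta_{R}(2s-1)/\cos\pi s$. We thus obtain
\begin{equation}
\kappa_{1}+\tfrac{1}{2}\kappa_{0}=\beta-\tfrac{1}{2}\log2. \label{cancel}
\end{equation}

\begin{prop}
For $4\leq R\leq g$ we have
\[\log\max T\leq C\bigg(\frac{g}{\sqrt{R}}+\sum_{\gamma\ \mathrm{primitive},\ \ell(\gamma)<R}\frac{1}{\ell(\gamma)}\bigg).\] \label{supbound}
\end{prop}

\begin{proof}
We may assume that $T(\zeta)\neq0$. Split the Mellin integrals that define the two determinants at $U=R/4$. In the range $t\geq U$ the non-zero eigenvalues contribute negatively to $\log\det$, so we may discard that range. We may also discard $W_{1}\geq0$ in the determinant of $\Delta$. This leaves
\begin{align*}
\log\det\square_{\xi}&\leq(g-1)\bigg(\kappa_{1}+\int_{U}^{\infty}I_{1}\frac{dt}{t}\bigg)+\int_{0}^{U}W_{1}\frac{dt}{t},\\
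\log{\det}'\Delta&\leq(g-1)\bigg(\kappa_{0}+\int_{U}^{\infty}I_{0}\frac{dt}{t}\bigg)+\log U+C,
\end{align*}
where $\log U+C$ accounts for the removal of the zero eigenvalue. For $t\geq1$ we have $I_{0}\leq I_{1}\leq C/\sqrt{t}$. On substituting into Proposition \ref{boson}, the constants multiplying $g$ cancel by Equation \eqref{cancel}. Since $\log R\leq Cg/\sqrt{R}$, we get
\[\log T(\zeta)\leq\frac{Cg}{\sqrt{R}}+\int_{0}^{U}W_{1}\frac{dt}{t}\leq\frac{Cg}{\sqrt{R}}+\sum_{\gamma}\frac{\ell_{0}(\gamma)\,e^{-\ell(\gamma)^{2}/R}}{2\ell(\gamma)\sinh(\ell(\gamma)/2)}.\]

The iterates of a primitive geodesic of length $\ell_{0}<R$ contribute at most $\sum_{n\geq1}1/(n^{2}\ell_{0})\leq2/\ell_{0}$. Every other geodesic has length $\ell\geq R$ and contributes at most $Ce^{-3\ell/2}$. By Lemma 6.6.4 of \cite{Bu}, at most $(g-1)e^{\ell+6}$ of these have length up to $\ell$. Their total is thus at most $Cge^{-R/2}$.
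\end{proof}

\begin{thm}
In every sufficiently large genus there is a compact Riemann surface with $M(L)\leq e^{L+Cg/\sqrt{\log g}}$ for all $L>0$. Hence for $1\leq L\leq\frac{g}{2}$,
\[L-C\log g\leq\min_{X}\log M(L)\leq L+\frac{Cg}{\sqrt{\log g}}.\] \label{sharp}
\end{thm}

\begin{proof}
Every large genus has a hyperbolic surface whose systole is at least $c\log g$ (\cite{KS}, \cite{LP}). Apply Proposition \ref{supbound} with $R=c\log g$, for which the sum is empty, and then Lemmas \ref{thetaconst} and \ref{countup}. The lower bound is Theorem \ref{main}.
\end{proof}

\section{Rigidity in the Extremal Case \label{Rigid}}

We show next that attaining the lower bound at the single value $L=\frac{g}{2}$ determines the growth rate at every radius. By Lemma \ref{thetaconst}, condition (ii) below is a statement about theta constants.

\begin{thm}
For a sequence of compact Riemann surfaces with $g\to\infty$, the following are equivalent:
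\begin{enumerate}[(i)]
\item $M(g/2)=e^{g/2+o(g)}$;
\item $\vartheta(1)=e^{o(g)}$;
\item $M(\alpha g)=e^{g\phi(\alpha)+o(g)}$ for every $\alpha>0$.
\end{enumerate}
When they hold, $4^{g-o(g)}$ theta constants with half-integer characteristics are non-zero. If also $\operatorname{diam}_{\rho}X=o(g)$, then (iii) holds with $N$ in place of $M$. \label{rigid}
\end{thm}

\begin{proof}
Let $\mu(s)=-\vartheta'(s)/\vartheta(s)$ be the mean of $\nu$ with respect to the weights $e^{-s\nu(\lambda)}$. It decreases with $s$, and differentiating Equation \eqref{funceq} gives
\begin{equation}
s\mu(s)+s^{-1}\mu(1/s)=g. \label{mean}
\end{equation}

Assume (i). Proposition \ref{flux} with $L=\frac{g}{2}$ gives
\[\sum_{\nu(\lambda)\leq g/2-2}e^{-\nu(\lambda)}\leq S(g/2)\leq e^{o(g)}.\]
We continue in the spirit of \cite{HKS}. Fix $s>1$. Equation \eqref{mean} yields $\mu(s)\leq g/(s+s^{-1})$, and $s+s^{-1}>2$. By Markov's inequality, for large $g$ the periods with $\nu\leq\frac{g}{2}-2$ carry a proportion of $\vartheta(s)$ that is bounded below in terms of $s$. Hence $\vartheta(s)=e^{o(g)}$. Now $1\leq\vartheta(1)\leq\vartheta(1/s)=s^{g}\vartheta(s)$, and letting $s\to1$ gives (ii).

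Assume (ii). Lemma \ref{countup} gives the upper bounds in (iii), and Theorem \ref{main} gives the lower bound for $\alpha\leq\frac{1}{2}$.

Let $\alpha>1$. By Equation \eqref{funceq} we have $\vartheta(s)=s^{-g}e^{o(g)}$ for every fixed $s<1$. Chernoff's inequality then shows that for any $\delta>0$, the periods with $|\nu-\alpha g|\leq\delta g$ carry at least half of $\vartheta(1/\alpha)$ when $g$ is large. As $\vartheta(1/\alpha)\geq\alpha^{g}$, we obtain
\begin{equation}
\#\{\lambda\in\Lambda:|\nu(\lambda)-\alpha g|\leq\delta g\}\geq\tfrac{1}{2}e^{g(\phi(\alpha)-\delta)}. \label{shell}
\end{equation}
Since $\phi$ is continuous, this proves the lower bound for $\alpha>1$, even for $N$.

Let $\frac{1}{2}<\alpha<1$ and $L=\alpha g$. Equation \eqref{mean} at $s=1$ says that $\sum_{\lambda}e^{-\nu(\lambda)}\big(g-2\nu(\lambda)\big)=0$. Therefore
\[S(L)=\sum_{\lambda\in\Lambda}\big[1-\psi\big(\nu(\lambda)\big)\big]e^{-\nu(\lambda)}\big(2\nu(\lambda)-g\big),\]
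and for large $g$ all these terms are non-negative. Equation \eqref{shell} at $1+2\delta$ provides at least $\frac{1}{2}e^{(1-\delta)g}$ periods with $g\leq\nu\leq(1+3\delta)g$. Thus $S(L)\geq e^{-4\delta g}$ for every $\delta>0$ and all large $g$. Proposition \ref{flux} now gives $M^{*}(L)\geq e^{L-o(g)}$. The case $\alpha=1$ follows by monotonicity.

So (ii) implies (iii), which contains (i). The claim about theta constants follows from Lemma \ref{thetaconst}. For $\alpha\leq1$ the lower bounds were proved for $M^{*}$, so they pass to $N$ by Lemma \ref{AJ} when $\operatorname{diam}_{\rho}X=o(g)$.
\end{proof}

\section{Some Examples \label{Examples}}

We end by comparing Jacobians with other abelian varieties, and by exhibiting surfaces to which Theorem \ref{rigid} applies.

\smallskip

Buser and Sarnak \cite{BS} showed that in every dimension there is a principally polarized abelian variety with $\pi m(\Lambda)\geq(2\cdot g!)^{1/g}\geq g/e$. If $n\geq2$ of its periods lie in a ball with $L=g/6$, then Equation \eqref{pairs} gives $\frac{g}{e}\leq\frac{g}{3}\cdot\frac{n}{n-1}$, and so $n\leq10$. Every Jacobian, by contrast, has a ball of this radius containing at least $ce^{g/6}/g^{2}$ periods.

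\smallskip

Now consider surfaces whose systole $R$ tends to infinity, such as the congruence covers of arithmetic surfaces studied in \cite{BS}. Proposition \ref{supbound} shows that they satisfy the conditions of Theorem \ref{rigid}. Here $\rho$ is the hyperbolic metric, and packing discs of radius $R/2$ along a shortest path gives $\operatorname{diam}_{\rho}X\leq CgRe^{-R/2}=o(g)$. Hence $N(\alpha g)=e^{g\phi(\alpha)+o(g)}$ for all $\alpha>0$. The volume of the ball $\nu\leq\alpha g$ is $(e\alpha)^{g}e^{o(g)}$, so the number of periods in it exceeds its volume exponentially exactly when $\alpha<1$.

Lemma \ref{thetaconst} also shows that these surfaces have at least $4^{g-Cg/\sqrt{R}}$ non-vanishing theta constants. The bound of Pareschi and Salvati Manni \cite{PS}, valid for all principally polarized abelian varieties, is $3^{g}$.

\end{document}
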